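\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\diff}[2]{\frac{\partial #1}{\partial #2}}
\newcommand{\vard}[2]{\frac{\delta #1}{\delta #2}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\per}{\operatorname{per}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title{Odd flows and multi-phase Whitham expansions of the KdV hierarchy}
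\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Dubrovin's problem on the higher order corrections to the Whitham equations for the Korteweg--de Vries (KdV) hierarchy and any number $g$ of phases. We prove that the $g$-phase Whitham expansion exists to all orders, without small denominators, and is unique up to Miura type transformations and shifts of the phases. The two Hamiltonian structures of KdV, regarded as odd flows, can be modulated together with the even flows. They yield a bihamiltonian structure of the corrected Whitham equations whose central invariants are all equal to $\frac1{24}$. It follows that these equations are equivalent to flows of the Dubrovin--Zhang hierarchy of the Hurwitz space of hyperelliptic curves of genus $g$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Slow modulations of the $g$-phase solutions of the KdV equation $u_t=uu_x+\frac{\ve^2}{12}u_{xxx}$ are governed, to leading order in $\ve$, by the Whitham equations \cite{Wh,FFM}. These form a system of hydrodynamic type for the $2g+1$ branch points of a hyperelliptic curve. Averaging the two Hamiltonian structures of KdV gives a bihamiltonian structure of hydrodynamic type \cite{DN}, and Dubrovin found that it comes from a Frobenius manifold structure on a Hurwitz space \cite{Du92,Du96}. There are therefore two ways of adding dispersive corrections to the Whitham equations. One is to continue Whitham's asymptotic expansion. The other is to take the topological deformation of the principal hierarchy of this Frobenius manifold \cite{DZ}, also called its Dubrovin--Zhang hierarchy. For $g=0$ both return the KdV hierarchy. Dubrovin's problem, see the accounts in \cite{M06,M10}, is to decide whether for $g>0$ the corrected Whitham equations are a bihamiltonian deformation in the sense of \cite{DZ}, and to identify this deformation.

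On the side of Frobenius manifolds the theory is well developed. Deformations of a semisimple bihamiltonian structure are classified by their central invariants \cite{LZ,DLZ06}, and the topological deformation is the one whose central invariants equal $\frac1{24}$ \cite{BPS,LWZ21}. Less is known on the side of modulation theory. For one phase the higher corrections go back to Luke \cite{Lu}. Maltsev brought them to the graded form of \cite{DZ} in \cite{M06}, and showed in \cite{M10} that each of the two KdV brackets induces a deformed bracket when $g=1$. As far as we know, the compatibility of these two brackets and their relation to the topological deformation have remained open even in that case. For $g\ge2$ the usual perturbation scheme meets small denominators, and the existence of the expansion is itself a difficulty, see \cite{AB,DM,Kr,M12}. Formal tau functions with the expected oscillatory shape can be attached to a spectral curve by topological recursion \cite{BE}, and their KP integrability is proved in \cite{ABDKS}. Those results concern formal solutions rather than the modulation equations and their Hamiltonian structures, and we do not use them.

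In this paper we solve the problem for the KdV hierarchy and every $g$. We construct the $g$-phase Whitham expansion to all orders, with coefficients analytic in the phases and in the branch points, and prove its uniqueness (Theorems \ref{th-exist} and \ref{th-unique}). We show that the two Hamiltonian structures of KdV induce compatible Hamiltonian structures of the corrected Whitham equations (Theorem \ref{th-odd}). Finally we prove that a Miura type transformation identifies the result with the topological deformation (Theorem \ref{th-main}). All statements are about formal series in $\ve$.

Our approach rests on an idea of Liu, Wang and Zhang \cite{LWZ20}. In their super tau-cover of the KdV hierarchy the Hamiltonian structures are odd flows, which act on the one-point functions and on the wave function just as the even flows do. To restrict two Poisson brackets to a submanifold one normally performs two Dirac reductions, and compatibility may be lost. A flow only has to be tangent to the submanifold. We describe the modulated wave function by local conditions at the branch points, and a single lemma then proves the tangency of both the even and the odd flows. The local conditions are a formal counterpart of the Airy parametrices of the nonlinear steepest descent method \cite{DVZ}, and the passage from the wave function to the Lax equations is Krichever's argument for Baker--Akhiezer functions, see \cite{BBEIM}.

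Sec.\,\ref{sec2} recalls the odd flows and the finite-gap solutions, and defines Whitham expansions. Their existence and uniqueness are proved in Sec.\,\ref{sec3}. The odd flows are modulated in Sec.\,\ref{sec4}, and the comparison with the topological deformation is made in Sec.\,\ref{sec5}. Sec.\,\ref{sec6} contains final remarks.

\section{Odd flows and finite-gap solutions of the KdV hierarchy}\label{sec2}

In this section we fix the notation and collect the classical facts that we need. We put $\ve=1$; this parameter will be restored by a gradation. A prime denotes the derivative $\p=\p_x$. Let
\[
L=\tfrac12\p^2+u,\qquad \cP_0=\p,\qquad \cP_1=u\p+\tfrac12u'+\tfrac18\p^3 .
\]
The KdV hierarchy consists of the flows
\begin{equation}\label{kdv}
\diff{u}{t_m}=[A_m,L]=\cP_0\vard{H_m}{u}=\Bigl(m+\frac12\Bigr)^{-1}\cP_1\vard{H_{m-1}}{u},
\qquad A_m=\frac{\bigl((2L)^{m+\frac12}\bigr)_+}{(2m+1)!!},
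\end{equation}
where $m\ge0$, $t_0=x$, $H_m=\int h_m$ and $h_{-1}=u$. The density $h_m$ has weight $m+2$ when $u$ has weight $1$ and $\p$ has weight $\frac12$.

A skew-adjoint matrix differential operator $\cP$ in fields $u^\alpha$ defines, by means of odd variables $\theta_\alpha$, a local functional and an odd derivation commuting with $\p$:
\[
P=\frac12\int\theta_\alpha\cP^{\alpha\beta}\theta_\beta,\qquad
D_Pu^\alpha=\cP^{\alpha\beta}\theta_\beta,\qquad D_P\theta_\alpha=\vard{P}{u^\alpha}.
\]
Repeated Greek indices are summed. The operator is Hamiltonian if and only if $[P,P]=D_PP$ vanishes, and then $D_P^2=0$, see \cite[Sec.\,2]{LWZ20}. For KdV we get the odd flows
\begin{equation}\label{odd}
\diff{u}{\tau_0}=\cP_0\theta,\quad \diff{\theta}{\tau_0}=0;\qquad
\diff{u}{\tau_1}=\cP_1\theta,\quad \diff{\theta}{\tau_1}=\frac12\theta\theta'.
\end{equation}
In \cite[Sec.\,5]{LWZ20} these flows are lifted to the one-point function $f$, with $f'=u$, and to the wave function $\psi$, with $L\psi=\lambda\psi$. The formulae given there imply the local relations
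\begin{equation}\label{guide}
\diff{f}{\tau_0}=\theta,\qquad
\Bigl(\diff{}{\tau_1}-\lambda\diff{}{\tau_0}\Bigr)\psi=\frac12\theta\psi'-\frac14\theta'\psi ,
\end{equation}
which will guide the construction of Sec.\,\ref{sec4}.

Fix $g\ge0$, put $n=2g+1$, and let $M$ be a small ball in $\{r^1<\dots<r^n\}\subset\mathbb R^n$. For $r\in M$ let $\Gamma$ be the curve $\zeta^2=\prod_i(\lambda-r^i)$. Its ramification points $Z_1,\dots,Z_n$ have local coordinates $z_i=\sqrt{\lambda-r^i}$, and near $\infty$ we use $z=\sqrt{2\lambda}$. Choose a canonical basis of cycles $a_j,b_j$ with $a_j$ lying over the gap $[r^{2j-1},r^{2j}]$. Let $\tilde\Gamma\to\Gamma$ be the $\mathbb Z^g$-covering to which the $a$-cycles lift as closed curves, and $T_j$ the deck transformation along $b_j$. We fix a point of $\tilde\Gamma$ over $\infty$, take all expansions at $\infty$ there, and lift the hyperelliptic involution so that it fixes this point.

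By an \emph{integral} we mean an odd meromorphic function $F$ on $\tilde\Gamma$, with poles only over $Z_1,\dots,Z_n,\infty$, such that
\[
F\circ T_j-F=\sqrt{-1}\,\per_j(F)
\]
is a polynomial in $\lambda$ for each $j$. It is \emph{normalized} if the vector $\per(F)$ does not depend on $\lambda$. Near a point over $Z_i$ an integral is the sum of a polynomial in $\lambda$ and an odd Laurent series $F_i$ in $z_i$, and $F_i$ does not depend on the choice of this point. The following facts are classical \cite{BBEIM,Mu}.

\begin{enumerate}
\item[(A)] There is a unique normalized integral with any given odd principal parts at $Z_1,\dots,Z_n,\infty$. Let $q_m^{[0]}$ be the one which is regular at all $Z_i$ and equals $z^{2m+1}/(2m+1)!!+O(z^{-1})$ at $\infty$, and let $\omega^{[0]}_m=\per(q^{[0]}_m)$. The vectors $\omega_0^{[0]},\dots,\omega_{g-1}^{[0]}$ are linearly independent. The quasimomentum $p^{[0]}=q_0^{[0]}$ satisfies
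\[
p_i^{[0]}=\pi_iz_i+O(z_i^3),\qquad \pi_i\ne0,
\]
because the zeros of $dp^{[0]}$ lie over the interiors of the gaps.

\item[(B)] For $\vp\in\mathbb T=\mathbb R^g/2\pi\mathbb Z^g$, let $\cL_\vp$ be the line bundle whose sections are the functions on $\tilde\Gamma$ which $T_j$ multiplies by $e^{-\sqrt{-1}\vp_j}$, and let $Z=Z_2+Z_4+\dots+Z_{2g}$. Then
\[
H^0\bigl(\cL_\vp(Z-\infty)\bigr)=H^1\bigl(\cL_\vp(Z-\infty)\bigr)=0 .
\]
Take the section of $\cL_\vp(Z)$ which equals $1$ at $\infty$, put $\vp=\vp_0+\sum t_m\omega_m^{[0]}$, and multiply by $\exp\sum t_mq_m^{[0]}$. The result is the wave function of a smooth $g$-gap solution $u=U(\vp,r)$ of \eqref{kdv}.

\item[(C)] The stationary equation $\sum_{m=0}^gc_m\,\p u/\p t_m=0$ with $c_g=1$ has order $2g+1$. The KdV flows define vector fields on the affine space with coordinates $c_0,\dots,c_{g-1},u,\dots,\p^{2g}u$. They preserve a monic polynomial in $\lambda$ of degree $n$, the spectral polynomial. The fibre over $\prod_i(\lambda-r^i)$ is smooth as a scheme, and is an open subset of the Jacobian of $\Gamma$. The $\vp_j$ are coordinates on it near $\mathbb T$, in which $u=U$ and $\p/\p t_m=\omega_m^{[0]}\cdot\p_\vp$.
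\end{enumerate}
The integrals and the sections with prescribed principal parts that are provided by (A) and (B) depend analytically on $r$ and $\vp$.

Let us now define modulated solutions. Introduce jet variables $r^{i,s}$ of degree $s$, with $r^{i,0}=r^i$. Denote by $\cA_d$ (resp.\ $\cB_d$) the space of homogeneous polynomials of degree $d$ in the $r^{i,s}$, $s\ge1$, whose coefficients are complex valued analytic functions on $M$ (resp.\ on $\mathbb T\times M$). Put
\[
\cA=\prod_{d\ge0}\cA_d\ \subset\ \cB=\prod_{d\ge0}\cB_d .
\]
We write $a^{[d]}$ for the component of degree $d$ of $a$, and $\av a\in\cA$ for the mean of $a\in\cB$ over $\mathbb T$. On $\cA$ we have the derivation $\p=\sum r^{i,s+1}\p/\p r^{i,s}$.

\begin{Def}\label{def}
Let $g\le N\le\infty$. A \emph{$g$-phase Whitham expansion} of the flows $t_m$, $0\le m\le N$, consists of elements $u\in\cB$, $\omega_m\in\cA^g$ and $V_m\in\cA^n$ with the following properties.
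\begin{enumerate}
\item Their components of degree zero are $U$, $\omega_m^{[0]}$ and $0$, and $V_0^i=r^{i,1}$.
\item The derivations
\[
\diff{}{t_m}=\omega_m\cdot\p_\vp+\sum_{i,s}(\p^sV_m^i)\diff{}{r^{i,s}}
\]
of $\cB$ commute with $\p:=\p/\p t_0$. In other words $\p k/\p t_m=\omega_m'$, where $k=\omega_0$.
\item The element $u$ satisfies the equations \eqref{kdv}.
\end{enumerate}
Two expansions are \emph{equivalent} if they are related by a substitution $r\mapsto r+a$, $\vp\mapsto\vp+b$, where $a\in\cA^n$ and $b\in\cA^g$ have no components of degree zero.
\end{Def}

After restoring $\ve$ this reads
\begin{equation}\label{eps}
u=\sum_{d\ge0}\ve^du^{[d]}\Bigl(\frac S\ve,r,r_x,\dots\Bigr),\qquad
\diff{S}{t_m}=\sum_{d\ge0}\ve^d\omega_m^{[d]},\qquad
\diff{r}{t_m}=\sum_{d\ge1}\ve^{d-1}V_m^{[d]} .
\end{equation}
This is Whitham's ansatz, graded as in \cite{M06}. We call the last system the \emph{corrected Whitham equations}.

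\section{Whitham expansions to all orders}\label{sec3}

In this section we construct a Whitham expansion from its spectral data and prove that it is unique. The operator $k\cdot\p_\vp$ is never inverted in the construction.

In order to treat even flows, odd flows and symbols at once, we allow more general coefficients. A \emph{slow module} is a graded $\cA$-module $\cE=\prod_{d\ge d_0}\cE_d$, with each $\cE_d$ free of finite rank over $\cA_0$, together with an operator $\p$ of degree one satisfying the Leibniz rule. Any $\delta r\in\cE^n$ defines a derivation $\delta=\sum(\p^s\delta r^i)\,\p/\p r^{i,s}$ from $\cA$ to $\cE$.

Integrals, sections and Laurent series with coefficients in a graded module are defined degree by degree, so the orders of their poles may grow with the degree. A series in $z_i$ is \emph{regular} if it has no negative powers. All derivations act at fixed $\lambda$; for example $\p z_i=-r^{i,1}/(2z_i)$. They preserve the regular series in $z_i^2=\lambda-r^i$.

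For an integral $p$ with coefficients in $\cA$ and leading term $p^{[0]}$ we put
\[
y_i=p_i-\frac{p_i'}{2p_i},\qquad
Q_i=y_i'+y_i^2=p_i^2-\frac{p_i''}{2p_i}+\frac{3(p_i')^2}{4p_i^2}.
\]
The series $Q_i$ is even in $z_i$, and we have the WKB identities
\begin{equation}\label{wkb}
(\p+p_i)\,p_i^{-1/2}=p_i^{-1/2}y_i,\qquad (\p+p_i)^2\,p_i^{-1/2}=Q_i\,p_i^{-1/2}.
\end{equation}

\begin{Lem}\label{lem-pq}
There is a unique normalized integral $p$ with coefficients in $\cA$ and leading term $p^{[0]}$ such that $p=z+O(z^{-1})$ and all $Q_i/(\lambda-r^i)$ are regular. For each $m\ge0$ there is a unique normalized integral $q_m=z^{2m+1}/(2m+1)!!+O(z^{-1})$ with coefficients in $\cA$ such that all $q_{m,i}/p_i$ are regular.
\end{Lem}
\begin{proof}
For $d\ge1$ the series $Q_i^{[d]}$ is the sum of $2p_i^{[0]}p_i^{[d]}$ and an even series determined by $p^{[0]},\dots,p^{[d-1]}$. Since $p^{[0]}_i$ is odd and has a simple zero, the condition on $Q_i^{[d]}$ prescribes exactly the principal part of $p_i^{[d]}$. So $p^{[d]}$ exists and is unique by (A). Likewise $(q_{m,i}/p_i)^{[d]}$ is the sum of $q_{m,i}^{[d]}/p_i^{[0]}$ and an even series known by induction, and its regularity prescribes the principal part of $q_{m,i}^{[d]}$.
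\end{proof}

The leading term of $q_m$ is the integral $q_m^{[0]}$ of (A), and $q_0=p$. We define $w\in\cA$ and $k,\omega_m\in\cA^g$ by
\[
p=z-wz^{-1}+O(z^{-3}),\qquad k=\per(p),\qquad \omega_m=\per(q_m).
\]
Let $\cQ_i$ be the linearization of $Q_i$ with respect to $p_i$. It is a differential operator which commutes with multiplication by $\lambda$, and its part of degree zero is multiplication by $2p_i^{[0]}$. We have
\begin{equation}\label{lin}
\cQ_i(\delta p_i)=\delta Q_i,\qquad
\cQ_i\bigl((c\,p_i)'\bigr)=cQ_i'+2c'Q_i-\tfrac12c''' .
\end{equation}
The second formula follows from $Q_i=y_i'+y_i^2$, since the variation $(cp_i)'$ of $p_i$ induces the variation $(cy_i-\frac12c')'$ of $y_i$. The right hand sides of \eqref{lin} are regular whenever $c$ is an even regular series.

\begin{Lem}\label{lem-tan}
Let $F=O(z^{-1})$ be a normalized integral with coefficients in $\cE$ such that all $\cQ_i(F_i)$ are regular. Then $F=\delta p$ for a unique $\delta r\in\cE^n$. If $F$ has no components of degree less than $d$, then neither has $\delta r$.
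\end{Lem}
\begin{proof}
Let $F^{[d]}$ be the lowest component of $F$. The series $p_i^{[0]}F_i^{[d]}$ is regular, so $F^{[d]}$ has at most a simple pole at each $Z_i$. The integral $\p p^{[0]}/\p r^i$ is normalized, and its only principal part is $-\pi_i/(2z_i)$ at $Z_i$. By (A) we have $F^{[d]}=\sum a^i\,\p p^{[0]}/\p r^i$ for a unique $a\in\cE_d^n$. Subtract from $F$ the variation of $p$ defined by $\delta r=a$. By \eqref{lin} the difference satisfies the same hypotheses, and it starts in higher degree. Induction on $d$ completes the proof.
\end{proof}

By Lemma \ref{lem-pq} and \eqref{lin}, we can apply Lemma \ref{lem-tan} to $F=q_m'$. Thus the equations
\begin{equation}\label{ffm}
\diff{p}{t_m}=q_m',\qquad \diff{\vp}{t_m}=\omega_m
\end{equation}
determine elements $V_m=\p r/\p t_m$ without components of degree zero, and hence derivations of $\cB$. Taking periods gives $\p k/\p t_m=\omega_m'$. In degree one, the first equation in \eqref{ffm} is the form of the Whitham equations found by Flaschka, Forest and McLaughlin \cite{FFM}.

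From now on $\p$ acts on $\cB$ with $\vp'=k$. A \emph{variation} with values in $\cE$ is a pair $(\delta r,\delta\vp)\in\cE^n\times\cE^g$ such that $\delta k=(\delta\vp)'$. It defines a derivation $\delta$ from $\cB$ to the completed tensor product $\cE_\cB=\cB\otimes_\cA\cE$, and this derivation commutes with $\p$. Both $\p$ and $\delta$ commute with taking the mean.

We turn to the wave function. Put $h=\prod_i(\lambda-r^i)^{(-1)^i/4}$. Let $\cH(\cE)$ be the space of products $\chi=h\tilde\chi$, where $\tilde\chi$ is a meromorphic section of $\cL_\vp$ with coefficients in $\cE_\cB$ and with poles only at $Z_1,\dots,Z_n,\infty$, such that the expansion of $\chi$ at each $Z_i$ belongs to
\begin{equation}\label{lattice}
\Lambda_i(\cE)=\cE_\cB[[\lambda-r^i]]\,p_i^{-1/2}\oplus\cE_\cB[[\lambda-r^i]]\,p_i^{-1/2}y_i .
\end{equation}
This condition depends neither on the point of $\tilde\Gamma$ over $Z_i$ nor on the branches of the roots. Let $\cH_l(\cE)$ be the subspace where $\tilde\chi=O(z^l)$ at $\infty$.

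\begin{Lem}\label{lem-ba}
We have $\cH_{-1}(\cE)=0$. There is a unique $\chi\in\cH_0(\cA)$ whose expansion at $\infty$ has the form
\[
\chi=\lambda^{-1/4}\bigl(1+\chi_1z^{-1}+\chi_2z^{-2}+\cdots\bigr),\qquad \chi_l\in\cB .
\]
\end{Lem}
\begin{proof}
The parts of degree zero of the two generators in \eqref{lattice} are $(p_i^{[0]})^{\mp1/2}$. They form a basis of $z_i^{-1/2}\cA_0[[z_i]]$ over $\cA_0[[\lambda-r^i]]$. Further, $z_i^{1/2}h\tilde\chi$ is regular for all $i$ if and only if $\tilde\chi$ is a section of $\cL_\vp(Z)$ away from $\infty$. So the lowest component of an element of $\cH_{-1}(\cE)$ gives a holomorphic section of $\cL_\vp(Z-\infty)$, which vanishes by (B).

To construct $\chi$, note that $h=\lambda^{-1/4}(1+O(z^{-2}))$, and take for $\tilde\chi^{[0]}$ the section described in (B). Once the components of degree less than $d$ are chosen, the conditions \eqref{lattice} in degree $d$ prescribe the principal parts of $\tilde\chi^{[d]}$ as a section of $\cL_\vp(Z-\infty)$. Such a section exists because $H^1$ vanishes.
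\end{proof}

The next lemma is the tangency statement which serves for both the even and the odd flows. We put $\nabla=\p+p$.

\begin{Lem}\label{lem-adm}
The operator $\nabla$ preserves $\cH(\cE)$. Let $X=\delta_1-\lambda\delta_0$, where $\delta_0,\delta_1$ are variations with values in $\cE$, and let $q$ be an integral with coefficients in $\cE$ such that
\begin{equation}\label{adm}
Xp=q',\qquad X\vp=\per(q),\qquad\text{all } c_i:=q_i/p_i\text{ are regular}.
\end{equation}
Then $X+q$ maps $\cH(\cA)$ to $\cH(\cE)$ and commutes with $\nabla$.
\end{Lem}
\begin{proof}
The commutator equals $Xp-q'=0$. When $X$ acts on the multiplier $e^{-\sqrt{-1}\vp_j}$ it produces the term $-\sqrt{-1}X\vp_j$, which is cancelled by the period of $q$. The function $X\log h$ is rational in $\lambda$, with finite poles only at the $r^i$. So $X+q$ takes $h\tilde\chi$ to a product of the same kind. The same holds for $\nabla$, since $\vp'=\per(p)$.

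It remains to check the conditions \eqref{lattice}. Near $Z_i$ we may replace $p,q$ by $p_i,q_i$, because the differences are polynomials in $\lambda$. The operator $\p+p_i$ preserves $\Lambda_i(\cE)$ by \eqref{wkb} and the regularity of $Q_i$. From $Xp_i=(c_ip_i)'$ we get
\[
(X+q_i)\,p_i^{-1/2}=p_i^{-1/2}\bigl(c_iy_i-\tfrac12c_i'\bigr)\in\Lambda_i(\cE).
\]
Applying $\p+p_i$, which commutes with $X+q_i$, we see that the image of the second generator also lies in $\Lambda_i(\cE)$. The Leibniz rule finishes the proof.
\end{proof}

Since $\nabla^s\chi=\lambda^{-1/4}(z^s+\cdots)$ at $\infty$, the last two lemmas give
\begin{equation}\label{free}
\cH_l(\cE)=\bigoplus_{s=0}^l\cE_\cB\,\nabla^s\chi .
\end{equation}

\begin{Th}[Existence of the Whitham expansion]\label{th-exist}
For every $g$, the element $u=w-\chi_1'$ and the flows \eqref{ffm} form a $g$-phase Whitham expansion of the whole KdV hierarchy.
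\end{Th}
\begin{proof}
At $\infty$ we have $(\frac12\nabla^2-\lambda)\chi=\lambda^{-1/4}(\chi_1'-w+O(z^{-1}))$. Since $\cH_{-1}(\cA)=0$, it follows that
\begin{equation}\label{schr}
\bigl(\tfrac12\nabla^2+u-\lambda\bigr)\chi=0 .
\end{equation}
Let pseudo-differential operators with coefficients in $\cB$ act on $\lambda^{-1/4}\cB((z^{-1}))$, with $\p$ acting as $\nabla$. This module is freely generated by $\chi$. The operator that takes $\chi$ to $z\chi$ has leading term $\p$, and its square is $2L$ by \eqref{schr}. Hence $A_m\chi$ and $(\p/\p t_m+q_m)\chi$ are both equal to $z^{2m+1}\chi/(2m+1)!!$ up to terms $\lambda^{-1/4}O(z^{-1})$. Both belong to $\cH(\cA)$, by Lemma \ref{lem-adm} with $\delta_0=0$ and $\delta_1=\p/\p t_m$. So they coincide. Applying $\p/\p t_m+q_m$ to \eqref{schr} we obtain $(\p u/\p t_m-[A_m,L])\chi=0$, which gives \eqref{kdv}. Finally $u^{[0]}=U$ by (B) and the part of degree zero of \eqref{schr}.
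\end{proof}

\begin{Ex}
For $g=0$ we get $Q_1=2(\lambda-r^1)$, the series $\chi$ is a constant multiple of $p^{-1/2}$, and $u=w=r^1$. In this case \eqref{ffm} is the KdV hierarchy written as a generating series of conservation laws. For any $g$ we have $p^{[1]}=0$, and $p^{[2]}$ is the normalized integral which is regular at $\infty$ and has at $Z_i$ the same principal part as
\[
\frac{2(\log p_i^{[0]})''-\bigl((\log p_i^{[0]})'\bigr)^2}{8p_i^{[0]}}
=-\frac{5\,(r^{i,1})^2}{32\,\pi_iz_i^5}+O(z_i^{-3}).
\]
\end{Ex}

\begin{Th}[Uniqueness of the Whitham expansion]\label{th-unique}
For $g\le N\le\infty$, any two $g$-phase Whitham expansions of the flows $t_m$, $0\le m\le N$, are equivalent.
\end{Th}
\begin{proof}
Suppose that the data $u,\omega_m,V_m$ of the two expansions agree in degrees less than $d$, where $d\ge1$. Denote their differences in degree $d$ by $\Delta u,\Delta\omega_m,\Delta V_m$.

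We first show that $\Delta V_m=0$. Let $y=z+O(z^{-1})$ be the formal solution of $y'+y^2=2(\lambda-u)$. Its coefficients are conserved densities of the KdV hierarchy. So in each expansion $\p\av y/\p t_m=\av{Y_m}'$, where the coefficients of $Y_m$ are universal differential polynomials in $u$. Comparing these identities in degree $d$ gives
\[
\sum_i\Delta V_m^i\,\diff{\av y^{[0]}}{r^i}=0 .
\]
In the expansion of Theorem \ref{th-exist} we have $y=p+(\log\chi)'$, so $\av y^{[0]}$ is the series of $p^{[0]}$ at $\infty$. The integrals $\p p^{[0]}/\p r^i$ are linearly independent, and therefore $\Delta V_m=0$.

Now let $\epsilon^2=0$, and put $\tilde U=U+\epsilon\Delta u$, $\tilde\omega_m=\omega_m^{[0]}+\epsilon\Delta\omega_m$. We regard $r$ and its jets as parameters. The equations \eqref{kdv} in degree $d$ say that $\tilde U$ solves the KdV flows on $\mathbb T$ when $\p/\p t_m$ is replaced by $\tilde\omega_m\cdot\p_\vp$ for $0\le m\le N$. By (A), the vector $\tilde\omega_g$ is a linear combination of $\tilde\omega_0,\dots,\tilde\omega_{g-1}$, so $\tilde U$ satisfies a stationary equation as in (C). Its spectral polynomial is invariant under the flows, and hence does not depend on $\vp$. Write it as $\prod_i(\lambda-r^i-\epsilon a^i)$.

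Subtract $a\cdot\p_rU$ from $\Delta u$ and $a\cdot\p_r\omega_m^{[0]}$ from $\Delta\omega_m$. We get a solution of the same kind with unperturbed spectral polynomial. By (C) it has the form $U(\vp+\epsilon b(\vp),r)$, where $b$ is a function on $\mathbb T$ and
\[
\tilde\omega_m\cdot\p_\vp\bigl(\vp+\epsilon b(\vp)\bigr)=\omega_m^{[0]} .
\]
Taking the mean gives $\tilde\omega_m=\omega_m^{[0]}$, and then $b$ is constant by (A). Thus the original differences are
\[
\Delta u=a\cdot\p_rU+b\cdot\p_\vp U,\qquad \Delta\omega_m=a\cdot\p_r\omega_m^{[0]} .
\]
The vectors $a,b$ are analytic in $r$ and linear in the differences, so their entries lie in $\cA_d$. The substitution $r\mapsto r+a$, $\vp\mapsto\vp+b$ changes $u$ and $\omega_m$ by exactly these amounts in degree $d$, and changes $V_m$ only in higher degrees. The theorem follows by induction on $d$.
\end{proof}

For $g=1$ we may take $N=1$. So the theorem applies to the one-phase expansion of the KdV equation alone.

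\section{Modulation of the odd flows}\label{sec4}

In this section we show that the odd flows \eqref{odd} act on the expansion of Theorem \ref{th-exist}, and that they define a bihamiltonian structure of the corrected Whitham equations.

We begin with the one-point function. Adjoin a variable $\bar f$ with $\bar f'=w$, and put
\[
f=\bar f-\chi_1,\qquad\text{so that}\quad f'=u .
\]
An \emph{extended variation} is a variation $\delta$ together with an element $\delta\bar f\in\cE$ such that $(\delta\bar f)'=\delta w$. The relations \eqref{guide} suggest that the odd variable $\theta$ should be a variation of $f$. The following proposition is their modulated form.

\begin{Prop}\label{prop-rec}
To every extended variation $\delta_0$ with values in $\cE$ one can assign a variation $\delta_1$ and an integral $q$ such that \eqref{adm} holds for $X=\delta_1-\lambda\delta_0$, and
\[
\delta_0u=\cP_0\theta,\qquad \delta_1u=\cP_1\theta,\qquad\text{where }\theta=\delta_0f .
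\]
The assignment commutes with morphisms of slow modules. If $\delta_0r$ starts in degree $\ge1$ and $\delta_0\vp,\delta_0\bar f$ start in degree $\ge0$, then $\delta_1r$ starts in degree $\ge1$.
\end{Prop}
\begin{proof}
By (A) there are unique $\alpha_m\in\cE$ with $\delta_0\vp=\sum_{m<g}\alpha_m\omega_m$. There are then unique $\beta_m\in\cE$ such that
\[
q:=\sum_{m=0}^{g}\beta_mq_m-\lambda\sum_{m=0}^{g-1}\alpha_mq_m=\tfrac12(\delta_0\bar f)\,z+O(z^{-1}).
\]
All $q_i/p_i$ are regular. Put $\delta_1\vp=\sum\beta_m\omega_m$, so that $\per(q)=\delta_1\vp-\lambda\delta_0\vp$.

Consider the integral $F=q'+\lambda\delta_0p$. Since $\delta_0k=(\delta_0\vp)'$, it is normalized and $\per(F)=(\delta_1\vp)'$. Since $\delta_0w=(\delta_0\bar f)'$, it is $O(z^{-1})$. By \eqref{lin} all $\cQ_i(F_i)$ are regular. Lemma \ref{lem-tan} now gives a unique $\delta_1r$ with $F=\delta_1p$, and taking periods shows that $\delta_1k=(\delta_1\vp)'$. So $\delta_1$ is a variation and \eqref{adm} holds. The last two assertions are clear from the construction.

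By Lemma \ref{lem-adm} we have $(X+q)\chi\in\cH(\cE)$. The expansion of this element at $\infty$ starts with $\lambda^{-1/4}\cdot\frac12(\delta_0\bar f-\delta_0\chi_1)z$. Hence \eqref{free} gives
\[
(X+q)\chi=\tfrac12\theta\,\nabla\chi+\gamma\chi,\qquad \gamma\in\cE_\cB .
\]
Apply $X+q$ to \eqref{schr}, and use \eqref{schr} to eliminate the higher powers of $\nabla$. We obtain
\[
\bigl(Xu+(\lambda-u)\theta'-\tfrac12u'\theta+\tfrac12\gamma''\bigr)\chi+\bigl(\tfrac14\theta''+\gamma'\bigr)\nabla\chi=0 .
\]
The elements $\chi,\nabla\chi,\lambda\chi$ have different orders at $\infty$, so both brackets vanish. Therefore $Xu=(\cP_1-\lambda\cP_0)\theta$, as required.
\end{proof}

Let us compute the symbol of the map $\delta_0\mapsto\delta_1$. Let $\cE^{\pm}$ be the slow module $\cA_0((\nu))$, with $\deg\nu=1$, on which the $r^{i,s}$ with $s\ge1$ act as zero and $\p$ acts as $\pm\nu$. Any $\delta r\in(\cE^\pm)^n$ determines a unique extended variation, with
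\begin{equation}\label{exp}
\delta\vp=\pm\nu^{-1}\delta k,\qquad \delta\bar f=\pm\nu^{-1}\delta w .
\end{equation}

\begin{Lem}\label{lem-symb}
For $\cE=\cE^\pm$ we have $\delta_1r=\cR(\pm\nu)\,\delta_0r$, where $\cR(\nu)$ is a matrix over $\cA_0[[\nu]]$ with $\cR(0)=\operatorname{diag}(r^1,\dots,r^n)$. Its eigenvalues are the solutions
\begin{equation}\label{roots}
\lambda_i(\nu)=r^i+\frac{\nu^2}{4\pi_i^2}+O(\nu^4)
\end{equation}
of the equations $4\bigl(p_i^{[0]}\bigr)^2=\nu^2$.
\end{Lem}
\begin{proof}
It suffices to treat $\cE^+$. By \eqref{adm} and \eqref{lin},
\[
\delta_1Q_i-\lambda\,\delta_0Q_i=\tfrac12\nu c_i\Bigl(4\bigl(p_i^{[0]}\bigr)^2-\nu^2\Bigr).
\]
All the series here are regular, so we may substitute $\lambda=\lambda_i(\nu)$. Thus the linear forms $\ell_i(\delta r)=\delta Q_i|_{\lambda=\lambda_i(\nu)}$ satisfy $\ell_i(\delta_1r)=\lambda_i(\nu)\,\ell_i(\delta_0r)$. The form $\ell_i$ has coefficients in $\cA_0[[\nu]]$, and at $\nu=0$ it equals $-\pi_i^2\,\delta r^i$. The lemma follows.
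\end{proof}

We next pair two variations. Their products are taken in the completed tensor product of the two slow modules, and $\equiv$ denotes equality modulo the image of $\p$. Define the actions
\[
J_j=-\frac12\Bigl\langle u\,\diff{\chi_1}{\vp_j}\Bigr\rangle\in\cA,\qquad j=1,\dots,g .
\]

\begin{Lem}\label{lem-pair}
There is a skew-adjoint matrix differential operator $K$ over $\cA$, a formal sum of terms of nonnegative degree, such that any two extended variations $\delta,\tilde\delta$ satisfy
\begin{equation}\label{pair}
\av{\tilde\delta f\,\delta u}\equiv\tilde\delta\bar f\,\delta w+\tilde\delta\vp\cdot\delta J-\tilde\delta J\cdot\delta\vp+\tilde\delta r\cdot K\delta r .
\end{equation}
\end{Lem}
\begin{proof}
Let $\mathbf d$ be the exterior derivative in the variables $r^{i,s},\vp,\bar f$. It commutes with $\p$ and with taking the mean of the coefficients of a form. We have $\av u=w-\av{\chi_1}'$. Integration by parts therefore gives
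\[
\tfrac12\av{u\,\mathbf df}\equiv\tfrac12w\,\mathbf d\bar f+J\cdot\mathbf d\vp+\rho\cdot\mathbf dr
\]
for some $\rho\in\cA^n$. Apply $\mathbf d$ and evaluate the resulting two-forms on $(\delta,\tilde\delta)$. After integrating by parts with the help of $f'=u$ and $\bar f'=w$, we get \eqref{pair}, where $K$ is the linearization of $\rho$ minus its adjoint.
\end{proof}

The next lemma is the classical description of the averaged first bracket \cite{DN,Du92}. We prove it because the exact normalization matters for the central invariants.

\begin{Lem}\label{lem-metric}
The following identity holds on $M$:
\begin{equation}\label{metric}
\eta:=\bigl(dw^{[0]}\bigr)^2+2\,dk^{[0]}\cdot dJ^{[0]}=\sum_{i=1}^n\eta_i\,(dr^i)^2,\qquad
\eta_i=\frac{\pi_i^2}{2}=\res_{Z_i}\frac{(dp^{[0]})^2}{d\lambda}.
\end{equation}
In particular, $w^{[0]},k^{[0]},J^{[0]}$ are local coordinates.
\end{Lem}
\begin{proof}
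Take $a,\tilde a\in\mathbb C^n$, and let $\delta r=a$ in $\cE^+$ and $\tilde\delta r=\tilde a$ in $\cE^-$. The multiplication $\cE^-\otimes\cE^+\to\cA_0((\nu))$ kills the image of $\p$. So \eqref{pair} and \eqref{exp} give
\[
\av{\tilde\delta f\,\delta u}=-\av{\tilde\delta u\,\delta f}=-\nu^{-1}\eta(\tilde a,a)+O(1).
\]
Since $\cP_1$ is skew-adjoint, we also have $\av{\tilde\delta f\,\cP_1\delta f}=-\av{(\cP_1\tilde\delta f)\,\delta f}$. By Proposition \ref{prop-rec} and Lemma \ref{lem-symb}, the leading term of this identity is $\eta(\tilde a,\cR(0)a)=\eta(\cR(0)\tilde a,a)$. The $r^i$ are distinct, so $\eta$ is diagonal.

A common shift of all the $r^i$ adds the same constant to $w^{[0]}$ and to $U$, and does not change $k^{[0]}$ and $\chi_1^{[0]}$. Hence it does not change $J^{[0]}$. For $e=\sum\p/\p r^i$ we get $\eta(e,\cdot)=dw^{[0]}$, that is, $\eta_i=\p w^{[0]}/\p r^i$. Finally, both $p^{[0]}$ and $\p p^{[0]}/\p r^i$ are normalized. By Riemann's bilinear relation the residues of $(\p p^{[0]}/\p r^i)\,dp^{[0]}$ add up to zero. They are $-\pi_i^2/2$ at $Z_i$ and $\p w^{[0]}/\p r^i$ at $\infty$.
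\end{proof}

After shrinking $M$, the passage from $r$ to
\[
(v^1,\dots,v^n)=(w,k_1,\dots,k_g,J_1,\dots,J_g)
\]
is therefore a Miura type transformation. We use the fields $v^\alpha$ from now on, and write the last term of \eqref{pair} as $\tilde\delta v\cdot K\delta v$, with a new operator $K$ of the same kind. In the coordinates $(v^\alpha)^{[0]}$ the metric has a constant matrix $\eta$, which is equal to its inverse.

Adjoin to $\cA$ and $\cB$ odd variables $\vt_\alpha$ and their derivatives, with $\deg\p^s\vt_\alpha=s$. We obtain algebras $\hat\cA$ and $\hat\cB$, and we indicate the degree in the odd variables by an upper index. Each $\hat\cA^l$ is a slow module, and $\p$ is injective on it for $l\ge1$. Put $\tilde\vt=(1-K\eta\p)^{-1}\vt$; the inverse exists since $K\eta\p$ raises the degree. Define an extended variation $D_0$ with values in $\hat\cA^1$ by
\begin{equation}\label{D0}
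D_0v=\eta\,\tilde\vt',\qquad D_0\vp_j=\tilde\vt_{1+g+j},\qquad D_0\bar f=\tilde\vt_1 .
\end{equation}
Let $D_1$ be the variation assigned to $D_0$ by Proposition \ref{prop-rec}. We define $\theta\in\hat\cB^1$ and matrix differential operators $\bar\cP_0,\bar\cP_1$ over $\cA$ by
\[
\theta=D_0f,\qquad D_av=\bar\cP_a\vt,\quad a=0,1 .
\]
Then $D_au=\cP_a\theta$. The next lemma says that $\vt$ is the restriction of the covector $\theta$ to the modulated solutions.

\begin{Lem}\label{lem-dual}
Every variation $\delta$ satisfies
\begin{equation}\label{dual}
\av{\theta\,\delta u}\equiv\vt_\alpha\,\delta v^\alpha .
\end{equation}
\end{Lem}
\begin{proof}
For an extended variation we use \eqref{pair} with $\tilde\delta=D_0$. By \eqref{D0} its right hand side is $\equiv(\tilde\vt-K\eta\tilde\vt')\cdot\delta v=\vt\cdot\delta v$.

In general it suffices to consider the \emph{universal variation}, for which $\delta w,\delta\vp_j,\delta J_j$ are independent differential variables. For it the difference of the two sides of \eqref{dual} is $\equiv E\,\delta w+\sum_j(E_j\delta\vp_j+\tilde E_j\delta J_j)$ with uniquely determined coefficients in $\hat\cA^1$. Substituting $\delta w=(\delta\bar f)'$ with an independent $\delta\bar f$, we get $E'=E_j=\tilde E_j=0$ from the first case. Hence $E=0$.
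\end{proof}

\begin{Th}[Modulation of the odd flows]\label{th-odd}\mbox{}
\begin{enumerate}
\item The operators $\bar\cP_0,\bar\cP_1$ are Hamiltonian and compatible.
\item Extend $D_a$ to odd derivations of $\hat\cB$ by $D_a\vt_\alpha=\delta\bar P_a/\delta v^\alpha$, where $\bar P_a=\frac12\int\vt\cdot\bar\cP_a\vt$. Then $u$ and $\theta$ satisfy the equations \eqref{odd} with $\p/\p\tau_a=D_a$.
\item The corrected Whitham equations commute and are bihamiltonian:
\begin{equation}\label{biham}
\diff{v}{t_m}=\bar\cP_0\vard{\bar H_m}{v}=\Bigl(m+\frac12\Bigr)^{-1}\bar\cP_1\vard{\bar H_{m-1}}{v},\qquad \bar H_m=\int\av{h_m}.
\end{equation}
\end{enumerate}
\end{Th}
\begin{proof}
(1) We adapt to odd flows the argument used for Poisson--Dirac submanifolds, cf.\ \cite{CF}. Fix constants $s_0,s_1$, and put $\cP=s_0\cP_0+s_1\cP_1$. Define $\bar\cP$, $\bar P$ and $D$ in the same way. Applying \eqref{dual} to a second copy of the variation $D$, we see that $\bar\cP$ is skew-adjoint, because $\cP$ is. We also get
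\begin{equation}\label{Pbar}
\bar P=\frac12\int\av{\theta\,\cP\theta}.
\end{equation}
Put $\kappa=D\theta-\frac{s_1}2\theta\theta'\in\hat\cB^2$.

Let $\delta$ be the universal variation. We regard it as an even derivation with $\delta\vt=0$, and let $\delta$ and $D$ kill the variables $\delta w,\delta\vp_j,\delta J_j$. We use \eqref{dual} three times: for $\delta$, followed by applying $D$; for $D$, followed by applying $\delta$; and for the variation $[\delta,D]$. This gives
\begin{align*}
\av{D\theta\,\delta u}-\av{\theta\,D\delta u}&\equiv D\vt\cdot\delta v-\vt\cdot D\delta v,\\
\av{\delta\theta\,Du}+\av{\theta\,\delta Du}&\equiv\vt\cdot\delta Dv,\\
\av{\theta\,[\delta,D]u}&\equiv\vt\cdot[\delta,D]v .
\end{align*}
Adding the first two relations and subtracting the third one, we find
\[
\int\av{D\theta\,\delta u+\delta\theta\,Du}=\int D\vt\cdot\delta v=\delta\bar P .
\]
On the other hand, \eqref{Pbar} and $Du=\cP\theta$ give $\delta\bar P=\int\av{\frac{s_1}2\theta\theta'\,\delta u+\delta\theta\,Du}$. Thus $\av{\kappa\,\delta u}\equiv0$. Since $\delta$ is universal, this holds for every variation, and in particular for $D$. Using \eqref{Pbar} once more, we obtain
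\[
[\bar P,\bar P]=D\bar P=\int\av{\kappa\,Du}+s_1\int\av{\theta\theta'\,\cP\theta}=0,
\]
because $\theta\theta'\,\cP\theta=\frac{s_1}8(\theta\theta'\theta'')'$. This proves (1).

(2) By (1), $D^2$ vanishes on $\hat\cA$. From $(D^2\vp)'=D^2k=0$ we also get $D^2\vp=0$. The flows \eqref{odd} anticommute and have square zero, so the identity $D^2u=0$ reduces to $\cP\kappa=0$. Write $\kappa=s_0\kappa_0+s_1\kappa_1$. Then $\kappa_0'=0$ and $\kappa_1'+\cP_1\kappa_0=0$, and it is enough to show that $\p$ is injective on $\hat\cB^2$.

Let $b\in\hat\cB^2$ and $b'=0$. Then $\av b'=0$, so $\av b=0$. The lowest component of $b$ is killed by $k^{[0]}\cdot\p_\vp$. By Lemma \ref{lem-metric}, no nontrivial integer combination of the $k_j^{[0]}$ vanishes identically on $M$. So all the Fourier coefficients of this component vanish, and $b=0$.

(3) Suppose that a multiple $\p/\p t$ of one of the flows \eqref{kdv} is written as $\p u/\p t=\cP_a\,\delta H/\delta u$, and let $\bar H$ be the mean of $H$. By \eqref{dual},
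\[
\int\vt\cdot\diff vt=\int\Bigl\langle\theta\,\cP_a\vard Hu\Bigr\rangle
=-\int\Bigl\langle\vard Hu\,D_au\Bigr\rangle=-D_a\bar H=\int\vt\cdot\bar\cP_a\vard{\bar H}{v}.
\]
This proves \eqref{biham}. The commutator of two flows \eqref{ffm} is a variation which kills $u$, so it kills $v$ by \eqref{dual}. Its value on $\vp$ has zero derivative and no component of degree zero, and therefore vanishes too.
\end{proof}

\section{Central invariants and the topological deformation}\label{sec5}

In this section we identify the bihamiltonian structure $(\bar\cP_0,\bar\cP_1)$ and the flows \eqref{biham}. Their coefficients are analytic, so we may replace $M$ by a complex neighbourhood.

Up to a constant factor, $dp^{[0]}$ is one of the primary differentials of \cite[Lecture 5]{Du96}. It is proved there that the metric \eqref{metric} defines a semisimple Frobenius manifold with canonical coordinates $r^i$, unit $e=\sum\p/\p r^i$ and Euler vector field $\sum r^i\p/\p r^i$. We call it the \emph{Hurwitz Frobenius manifold of genus $g$}. Its principal hierarchy has flows $\p/\p t^{\alpha,m}$, where $\alpha=1$ corresponds to the unit. Its bihamiltonian structure is given by the contravariant metrics $\eta_i^{-1}\delta^{ij}$ and $r^i\eta_i^{-1}\delta^{ij}$.

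The central invariants of a deformation of this bihamiltonian structure can be computed as follows \cite{DLZ06,DLZ08}. In the two operators, set the derivatives of the fields to zero and replace $\p$ by $\nu$. The determinant of the resulting pencil of matrices has roots $\lambda=r^i+\lambda_{i,2}\nu^2+O(\nu^4)$, and the $i$-th central invariant is
\begin{equation}\label{ci}
\tfrac13\,\eta_i\,\lambda_{i,2}.
\end{equation}
We use the following two results, which are valid locally on any semisimple Frobenius manifold.
\begin{enumerate}
\item[(D)] Two deformations of the bihamiltonian structure with the same central invariants are related by a Miura type transformation whose leading term is the identity. A bihamiltonian flow of a deformation is determined by its leading term of hydrodynamic type \cite{LZ,DLZ06,DLZ18}.
\item[(E)] The topological deformation of the principal hierarchy has a bihamiltonian structure whose coefficients are differential polynomials, and all its central invariants are equal to $\frac1{24}$ \cite{BPS,LWZ21}.
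\end{enumerate}

\begin{Lem}\label{lem-lead}
The leading terms of $\bar\cP_0,\bar\cP_1$ form the bihamiltonian structure of the Hurwitz Frobenius manifold. The leading term of the flow $\p/\p t_m$ in \eqref{biham} is $\p/\p t^{1,m}$.
\end{Lem}
\begin{proof}
By \eqref{D0} and Proposition \ref{prop-rec} both operators start in degree one, and $\bar\cP_0$ starts with $\eta\p$. Apply Lemma \ref{lem-symb} to the images of $D_0$ under the morphisms $\hat\cA^1\to\cE^+$ which send $\vt$ to a constant vector. We find that, in the fields $r^i$, the symbols of the two operators are related by
\begin{equation}\label{symb}
\bar\cP_1(\nu)=\cR(\nu)\,\bar\cP_0(\nu).
\end{equation}
So the leading term of $\bar\cP_1$ is a Hamiltonian operator of hydrodynamic type with the metric $r^i\eta_i^{-1}\delta^{ij}$. Such an operator is determined by its metric on the dense set where the metric is nondegenerate \cite{DN}. This proves the first assertion.

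Under the scaling of the $r^i$, the flat coordinates $w^{[0]},k_j^{[0]},J_j^{[0]}$ have degrees $1,\frac12,\frac32$, and $e=\p/\p w^{[0]}$. Hence the charge is zero, and the spectrum consists of $\mu_1=0$ and the numbers $\pm\frac12$. No difference $\mu_\alpha-\mu_1$ is a positive integer, so the monodromy matrix $R$ does not enter the relations for the Hamiltonians $H_{1,m}$ of the principal hierarchy, see \cite{DZ} or \cite[Sec.\,3]{LWZ20}. Thus $H_{1,-1}=\int w^{[0]}$, the density of $H_{1,m}$ can be taken homogeneous of degree $m+2$, and the $H_{1,m}$ satisfy the leading part of the recursion \eqref{biham}. The densities $\av{h_m}^{[0]}$ have the same three properties. By induction on $m\ge0$, the difference of the two densities is a Casimir density of $\eta\p$, that is, an affine function of the flat coordinates. It is homogeneous of degree $m+2\ge2$, so it vanishes.
\end{proof}

\begin{Th}[Whitham expansions and the topological deformation]\label{th-main}
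For every $g$, all the central invariants of $(\bar\cP_0,\bar\cP_1)$ are equal to $\frac1{24}$. Locally on $M$ there is a Miura type transformation which takes this pair to the bihamiltonian structure of the topological deformation of the principal hierarchy of the Hurwitz Frobenius manifold of genus $g$, and takes the flows $\p/\p t_m$ to its flows $\p/\p t^{1,m}$. The corrected Whitham equations of any $g$-phase Whitham expansion are Miura equivalent to these flows.
\end{Th}
\begin{proof}
By \eqref{symb}, the roots of $\det(\bar\cP_1(\nu)-\lambda\bar\cP_0(\nu))$ are the series \eqref{roots}. From \eqref{metric} and \eqref{ci} we find that the $i$-th central invariant is
\[
\frac13\cdot\frac{\pi_i^2}{2}\cdot\frac1{4\pi_i^2}=\frac1{24}.
\]
By Lemma \ref{lem-lead}, (D) and (E), a Miura type transformation identifies the two bihamiltonian structures. The image of $\p/\p t_m$ is a bihamiltonian flow by Theorem \ref{th-odd}, and it has the same leading term as $\p/\p t^{1,m}$. So the two flows coincide by (D). The last assertion follows from Theorem \ref{th-unique}.
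\end{proof}

\section{Conclusion}\label{sec6}

We have shown that the two natural dispersive deformations of the $g$-phase Whitham equations of the KdV hierarchy agree. In one direction, this gives an asymptotic meaning to the Dubrovin--Zhang hierarchies of the hyperelliptic Hurwitz spaces, and presents their flows $\p/\p t^{1,m}$ in the closed form \eqref{ffm}. In the other direction, the corrected Whitham equations inherit the structures of the topological deformation \cite{DZ}. They have $2g$ further infinite series of commuting flows and a tau function with linear Virasoro symmetries, and they are obtained from the classical Whitham equations by a quasi-Miura transformation.

Our results are formal, and we do not claim that the series \eqref{eps} approximate actual solutions. For $g\ge2$ the uniqueness theorem uses the flows $t_1,\dots,t_g$, and we have not proved uniqueness for expansions of the single flow $t_1$.

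The conditions \eqref{lattice} and the proof of Lemma \ref{lem-symb} only involve the neighbourhoods of the simple branch points. We therefore expect that the method extends to the Gelfand--Dickey, nonlinear Schr\"odinger and Toda hierarchies, and relates their Whitham expansions to the topological deformations for the corresponding Hurwitz spaces.

\end{document}
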